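\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\NG}{\mathcal{N}_G}
\newcommand{\KG}{\mathcal{K}_G}
\newcommand{\FC}{\mathrm{FC}_\infty}

\begin{document}
\title{Strong amenability of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a compactly generated, unimodular locally compact group is strongly amenable if and only if it has polynomial growth, and that neither hypothesis can be dropped. For every second countable Lie group, we compute the stabilizers of the universal minimal proximal flow. This extends the theorem of Frisch, Tamuz, and Vahidi Ferdowsi beyond discrete groups. Our proximal flows are spaces of near ultrafilters.
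\end{abstract}

\section{Introduction}

Let $G$ be a locally compact group. A \emph{$G$-space} is a nonempty Hausdorff space on which $G$ acts continuously, and a \emph{$G$-flow} is a compact $G$-space. A flow is \emph{minimal} if it has no proper subflow, and \emph{proximal} if the orbit closure of each pair of points meets the diagonal. There is a minimal proximal flow $\Pi(G)$ which maps onto all the others. Following Glasner \cite{G1}, call $G$ \emph{strongly amenable} if $\Pi(G)$ is a point. This property implies amenability and passes to quotients. Nilpotent groups have it, while some solvable groups do not \cite{G1}.

The problem of determining the strongly amenable groups goes back to \cite{G1}. Frisch, Tamuz, and Vahidi Ferdowsi \cite{FTV} solved it in the discrete case. Call $g\in G$ \emph{bounded} if its conjugacy class is relatively compact, and say that $G$ is \emph{ICC} if $1$ is its only bounded element.

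\begin{theorem}[\cite{FTV}]
A countable discrete group is strongly amenable iff it has no nontrivial ICC quotient. In particular, a finitely generated group is strongly amenable iff it is virtually nilpotent.
\end{theorem}

Glasner, Tsankov, Weiss, and Zucker \cite{GTWZ} then showed that a countable ICC group acts freely on $\Pi(G)$. For non-discrete groups there are individual examples, such as Glasner's minimal proximal flow of $\mathrm{SL}_2(\mathbb{R})$ which is not strongly proximal \cite{G2}, but we know of no comparable characterization. We prove two. Recall that $G$ has \emph{polynomial growth} if for each compact $C\subseteq G$, the Haar measure of $C^n$ is bounded by a polynomial in $n$.

\begin{theorem}
\label{Growth}
A compactly generated, unimodular locally compact group is strongly amenable iff it has polynomial growth.
\end{theorem}

Let $\FC(G)$ be the intersection of all closed normal subgroups with ICC quotient. Then $G/\FC(G)$ is itself ICC. Our Lie groups are second countable and need not be connected, so they include the countable groups.

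\begin{theorem}
\label{Lie}
If $G$ is a Lie group, then every point of $\Pi(G)$ has stabilizer $\FC(G)$. In particular, $G$ is strongly amenable iff it has no nontrivial ICC quotient.
\end{theorem}

For instance, $\mathrm{PSL}_n(\mathbb{R})$ and the $ax+b$ group have free minimal proximal flows. Section \ref{Examples} shows that for general locally compact groups, both implications of the discrete criterion fail. The same examples show that both hypotheses of Theorem \ref{Growth} are needed. We do not characterize strong amenability for the groups that these theorems leave out.

Our flows come from Zucker's solution \cite{Z} of the Generic Point Problem. There a flow $X$ is replaced by the space $S_G(X)$ of near ultrafilters of open sets, whose dynamics is read off from the combinatorics of open subsets of $X$. Zucker remarks that $X$ need not be compact. We apply the construction to $G$ itself, with a coarser topology designed to make the result proximal. Freeness comes from the following theorem of Le Boudec and Tsankov \cite{LT}, where $S_G(X)$ is called the universal irreducible extension.

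\begin{theorem}[\cite{LT}]
\label{Stab}
If $G$ is locally compact and $X$ is a $G$-flow, then the stabilizer map from $S_G(X)$ to the Chabauty space of closed subgroups of $G$ is continuous.
\end{theorem}

\subsection{Other sources}

The plan of Section \ref{Markers}, in which a random block is packed into a strongly irreducible system of markers, is adapted from \cite{FTV}. For non-discrete groups, two blocks have a continuum of relative positions, and we control these by an entropy condition on conjugation. The use of simple modules in Proposition \ref{PolySA} is modeled on the study of periodic points by Kitchens and Schmidt \cite{KS}.

\section{Proximal flows of near ultrafilters}

Write $\NG$ for the symmetric, open, relatively compact neighborhoods of $1$, and $\KG$ for the symmetric compact ones. Let $Y$ be a $G$-space. A family of nonempty open subsets of $Y$ is a \emph{near filter} if $VA_1\cap\dots\cap VA_k\neq\emptyset$ whenever $A_1,\dots,A_k$ belong to it and $V\in\NG$. The maximal near filters are the \emph{near ultrafilters}. They are closed upwards, and they form the set $S_G(Y)$.

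\begin{fact}[{\cite[Section 2]{Z}}]
\label{NU}
With the sets $N_A=\{p: A\notin p\}$ as a base and the action $gp=\{gA:A\in p\}$, the space $S_G(Y)$ is a $G$-flow. Each $p\in S_G(Y)$ has the following properties.
\begin{enumerate}
\item If $A$ is open and $A\notin p$, then $VA\notin p$ for some $V\in\NG$.
\item If finitely many open sets have dense union, then one of them is in $p$.
\end{enumerate}
\end{fact}

\begin{defin}
A $G$-space $Y$ is \emph{contracting} if for each nonempty open $A\subseteq Y$, there is a finite $E\subseteq G$ such that for all $y,y'\in Y$, some $e\in E$ has $ey,ey'\in A$.
\end{defin}

A contracting flow is minimal and proximal.

\begin{prop}
\label{Contracting}
If $Y$ is contracting, then so is $S_G(Y)$. If $Y$ has a point with trivial stabilizer, then so does $S_G(Y)$.
\end{prop}

\begin{proof}
Let $p,q\in S_G(Y)$ and $N_A\neq\emptyset$. By Fact \ref{NU}, some $VA$ is not dense, so $B=\mathrm{int}(Y\setminus VA)$ is nonempty. No near ultrafilter contains both $A$ and $B$. Choose $E$ for $B$ as in the definition. For $I\subseteq E$, put
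$$B_I=\bigcap_{e\in I}e^{-1}B\ \cap\bigcap_{e\in E\setminus I}\mathrm{int}(Y\setminus e^{-1}B).$$
These open sets have dense union, so there are $I,J$ with $B_I\in p$ and $B_J\in q$. Applying the property of $E$ to a point of $B_I$ and a point of $B_J$, we find $e\in I\cap J$. Then $B\in ep$ and $B\in eq$, so $ep,eq\in N_A$. By compactness, finitely many elements $e$ suffice for all pairs $(p,q)$.

Now let $y$ have trivial stabilizer, and let $p$ contain all open neighborhoods of $y$. If $g\neq 1$, there are an open $A\ni y$ and $V\in\NG$ with $VA\cap VgA=\emptyset$. Since $A\in p$ and $gA\in gp$, we have $gp\neq p$.
\end{proof}

For symmetric $C\ni 1$, call $M\subseteq G$ \emph{$C$-separated} if $uv^{-1}\notin C$ for distinct $u,v\in M$. Call $A,A'\subseteq G$ \emph{$C$-apart} if $CA\cap A'=\emptyset$. Both notions are invariant under right translation.

Until the end of Section \ref{Markers}, assume that $G$ is second countable. Fix a decreasing neighborhood base $V_n\in\NG$ and an increasing sequence $K_n\in\KG$ which eventually contains each compact set.

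\begin{prop}
\label{Tower}
Suppose there are $M_n\subseteq G$ and compact $R_n\subseteq G$, for $n\geq 1$, such that:
\begin{enumerate}
\item $1\in M_n$, and $M_n$ is $K_n$-separated;
\item if $k<n$ and $u\in M_n$, then $M_k\cap K_nu=(M_k\cap K_n)u$;
\item for all $g,h\in G$, there is $r\in R_n$ with $rg,rh\in V_nM_n$.
\end{enumerate}
Then $G$ acts freely on $\Pi(G)$.
\end{prop}

\begin{proof}
By (1) and (2), the $M_n$ decrease, and each $u\in M_k$ satisfies $uM_n\subseteq M_k$ for large $n$. Let $V\in\NG$, and consider $h=gvu\in gVM_k$. For small $W\in\NG$ and large $n$,
$$hWM_n=gv(uWu^{-1})uM_n\subseteq gVM_k.$$
So there is a topology on $G$ in which the sets $gVM_k$ form a base of open neighborhoods of $g$. Call this space $Y$.

If $g\neq 1$, choose $V$ and $k$ with $VgV\subseteq K_k\setminus\{1\}$. Then $gVM_k\cap VM_k=\emptyset$, so $Y$ is Hausdorff. Left multiplication $G\times Y\to Y$ is continuous, because $(hgWg^{-1})(gWM_k)=hgW^2M_k$. It is also free.

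Next we check that $Y$ is contracting. Given $g_0VM_k$, take $n\geq k$ with $V_n^2\subseteq V$ and a finite $E$ with $R_n\subseteq V_nE$. By (3), for any $g,h$ some $e\in E$ has $eg,eh\in V_n^2M_n\subseteq VM_k$. So $g_0E$ is as required.

By Proposition \ref{Contracting}, applied twice, $S_G(S_G(Y))$ is minimal and proximal, and it has an orbit with trivial stabilizers. This orbit is dense, so the flow is free by Theorem \ref{Stab}. Since $\Pi(G)$ maps onto it, $\Pi(G)$ is free too.
\end{proof}

\section{Markers}
\label{Markers}

Fix a right Haar measure $\mu$. For a nonempty finite $F\subseteq G$ and $U\in\NG$, put
$$U_F=\bigcap_{f\in F}f^{-1}Uf,\qquad H(F,U)=\log\frac{\max_{f\in F}\mu(f^{-1}Uf)}{\mu(U_F)}.$$

\begin{defin}
The group $G$ has \emph{zero entropy} if there are arbitrarily small $U\in\NG$ with the following property: for every $\epsilon>0$, there are arbitrarily large finite $U$-separated sets $F$ with $H(F,U)\leq\epsilon|F|$.
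\end{defin}

\begin{theorem}
\label{Free}
A second countable ICC group $G$ of zero entropy acts freely on $\Pi(G)$.
\end{theorem}

Fix such a group for the rest of the section. Both hypotheses are used only in the next lemma.

\begin{lemma}
\label{Block}
Let $C\in\KG$ and $V\in\NG$. There is a nonempty finite $F\subseteq G$ such that, with $\Omega=F^{-1}VCVF$, some finite $C$-separated $B\subseteq VF\Omega$ has the following property. For all $g,h\in\Omega$, there is $f\in F$ such that $B$ meets both $Vfg$ and $Vfh$.
\end{lemma}

\begin{proof}
Take $W\in\NG$ with $W^4\subseteq V$, and let $D$ be the closure of $WCCW$. Each element of the compact set $D\setminus W$ has a conjugate outside $D$. So there is a finite $Z\ni 1$ such that
\begin{equation}
\label{Conj}
\text{for every } g\in G, \text{ some } z\in Z \text{ has } zgz^{-1}\in W \text{ or } zgz^{-1}\notin D.
\end{equation}
Choose $U\subseteq W_Z$ as in the definition of zero entropy. We will take $F=ZF_0$, for a finite $U$-separated set $F_0$ chosen at the end. The constants $c,\delta,k$ below do not depend on $F_0$.

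First we discretize $\Omega$. Let $T\subseteq\Omega$ be maximal such that the sets $U_{F_0}t$, $t\in T$, are disjoint. With $D'=UZ^{-1}VCVZ$, these sets lie in $\bigcup_{f,f'\in F_0}f^{-1}D'f'$. Conjugation multiplies $\mu$ by a constant, so $\mu(f^{-1}D'f')=c\,\mu(f^{-1}Uf)$ with $c=\mu(D')/\mu(U)$. Hence
$$|T|\leq c\,|F_0|^2e^{H(F_0,U)}.$$
Each $g\in\Omega$ lies in $U_{F_0}U_{F_0}t$ for some $t\in T$, and then $W^2ft\subseteq W^4fg\subseteq Vfg$ for all $f\in F$. It is therefore enough to find a $C$-separated $B'\subseteq G$ such that
\begin{equation}
\label{Goal}
\text{for all } s,t\in T, \text{ there is } f\in F \text{ such that } B' \text{ meets } W^2fs \text{ and } W^2ft.
\end{equation}
Indeed, we can then take $B=B'\cap VF\Omega$, which is separated and relatively compact, hence finite.

Consider a Poisson process on $G$ with intensity $\mu$, counting points with multiplicity. Let $B'$ consist of those points $x$ of the process which are its only point in $Cx$. This set is $C$-separated. For $y\in G$, let $\mathcal{E}(y)$ be the event that the process has exactly one point in $CWy$, and that this point is in $Wy$. It has probability $\delta=\mu(W)e^{-\mu(CW)}$, and it implies that $B'$ meets $Wy$. If $yy'^{-1}\notin D$, then $\mathcal{E}(y)$ and $\mathcal{E}(y')$ are independent.

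Fix $s,t\in T$. For each $f_0\in F_0$, use (\ref{Conj}) to choose $f\in Zf_0$ such that $(fs)(ft)^{-1}$ is in $W$ or outside $D$. Attach to $f_0$ the event $\mathcal{E}(fs)$ in the first case, and $\mathcal{E}(fs)\cap\mathcal{E}(ft)$ in the second. This event has probability at least $\delta^2$, and it implies that $B'$ meets both $W^2fs$ and $W^2ft$. It depends only on the process in the region $Jf_0s\cup Jf_0t$, where $J=CWZ$.

Let $k$ bound the size of a $U$-separated subset of $J^{-1}J$. Each region meets at most $4k$ of the regions, including itself, so at least $|F_0|/4k$ of them are pairwise disjoint. The probability that (\ref{Goal}) fails is thus at most
$$|T|^2(1-\delta^2)^{|F_0|/4k}\leq c^2|F_0|^4\exp\big(2H(F_0,U)-\delta^2|F_0|/4k\big).$$
By zero entropy, we can choose $F_0$ to make this less than $1$.
\end{proof}

\begin{defin}
A nonempty family $\mathcal{X}$ of $n$-tuples of subsets of $G$ is \emph{$D$-irreducible}, for $D\in\KG$, if it is invariant under right translation and has the following property. Given any pairwise $D$-apart sets $A_i\subseteq G$ and any $x_i\in\mathcal{X}$, some $x\in\mathcal{X}$ agrees with $x_i$ on $A_i$ for every $i$. It is \emph{irreducible} if this holds for some $D$.
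\end{defin}

\begin{lemma}
\label{Family}
Let $C\in\KG$ and $V\in\NG$. There are an irreducible family $\mathcal{M}$ of $C$-separated sets and a compact $R\subseteq G$ such that for all $M,M'\in\mathcal{M}$, there is $r\in R$ such that both $M$ and $M'$ meet $Vr$.
\end{lemma}

\begin{proof}
Take $F,\Omega,B$ from Lemma \ref{Block}, and let $S\in\KG$ contain $C\cup VF\cup B$. A \emph{block} is a set $Bu$ with $u\in G$. A \emph{window at $u$} is a set $(B\cap VFh)h^{-1}u$ with $h\in\Omega$. It is a nonempty subset of $VFu$, and every block is a union of windows. Let $\mathcal{M}$ consist of the $C$-separated sets $M$ such that:
\begin{enumerate}
\item[(a)] $M$ is a union of windows;
\item[(b)] $M$ meets $CVFu$ for every $u\in G$;
\item[(c)] for every $u\in G$, there is $v\in S^3u$ with $Bv\subseteq M$.
\end{enumerate}
This family is invariant under right translation.

Let $M,M'\in\mathcal{M}$, and take $v\in S^3$ with $Bv\subseteq M$. By (a) and (b), $M'$ contains a window which meets $CVFv$. This window has the form $(B\cap VFh)h^{-1}gv$ with $g,h\in\Omega$. If $f$ is given by Lemma \ref{Block}, then both $M$ and $M'$ meet $Vfgv$. So we may take $R$ to be the closure of $F\Omega S^3$.

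It remains to prove irreducibility. Let the sets $A_i$ be pairwise $S^{23}$-apart, and let $M_i\in\mathcal{M}$. We allow the index set to be empty, which will show that $\mathcal{M}\neq\emptyset$. We build $M$ in three steps.

First, let $M_i'$ be the union of the windows contained in $M_i\cap S^5A_i$ and the blocks contained in $M_i\cap S^{11}A_i$. A window containing a point $x$ lies in $S^2x$, so $M_i'\supseteq M_i\cap S^3A_i$. The sets $M_i'$ are pairwise $C$-apart. Second, add a maximal family of pairwise $C$-apart blocks which are $C$-apart from every $M_i'\cup S^5A_i$. Third, add a maximal family of pairwise $C$-apart windows which are $C$-apart from everything chosen before and disjoint from every $A_i$. The union $M$ is $C$-separated, satisfies (a), and agrees with $M_i$ on $A_i$.

For (b), consider a window at $u$. By maximality, either it is not $C$-apart from $M$, or it meets some $A_i$. In the first case, $M$ meets $CVFu$. In the second, $CVFu\subseteq S^3A_i$, so $M$ contains the nonempty set $M_i\cap CVFu$.

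For (c), maximality shows that $Bu$ fails to be $C$-apart either from a block $Bv\subseteq M$ or from some $S^5A_i$. In the first case, $v\in S^3u$. In the second, $u\in S^7A_i$. The block that (c) provides for $M_i$ and $u$ then lies in $S^{11}A_i$, hence in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Free}]
We construct irreducible families $\mathcal{X}_n$ of $n$-tuples and elements $x^n\in\mathcal{X}_n$, starting from the empty tuple. Suppose that $\mathcal{X}_{n-1}$ is $D$-irreducible. Write $K=K_n$, and apply Lemma \ref{Family} to $KDK$ and $V_n$ to obtain $\mathcal{M}_n$ and $R_n$. Put
$$\mathcal{X}_n=\{(x,M)\in\mathcal{X}_{n-1}\times\mathcal{M}_n: x \text{ agrees with } x^{n-1}u \text{ on } Ku \text{ for every } u\in M\}.$$
For any $M\in\mathcal{M}_n$, the sets $Ku$ with $u\in M$ are pairwise $D$-apart, so some $x$ has $(x,M)\in\mathcal{X}_n$. Let $x^n$ be such a pair with $1\in M$. Its first $n-1$ coordinates agree with $x^{n-1}$ on $K_n$.

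To see that $\mathcal{X}_n$ is irreducible, let $(x_i,M_i)\in\mathcal{X}_n$, and let the sets $A_i$ be pairwise $D'$-apart, for a large $D'$ depending only on $K$, $D$, and $\mathcal{M}_n$. Choose $M\in\mathcal{M}_n$ agreeing with $M_i$ on $KDA_i$ for each $i$. The sets $A_i'=A_i\cup K(M\cap KDA_i)$, together with the sets $Ku$ for $u\in M\setminus\bigcup_iKDA_i$, are pairwise $D$-apart. Choose $x\in\mathcal{X}_{n-1}$ agreeing with $x_i$ on each $A_i'$, and with $x^{n-1}u$ on each of these sets $Ku$. Then $(x,M)\in\mathcal{X}_n$ agrees with $(x_i,M_i)$ on $A_i$.

As $n\to\infty$, the $k$-th coordinate of $x^n$ stabilizes on each compact set. Call its limit $M_k$. The first $k$ coordinates of $x^n$ always form an element of $\mathcal{X}_k$, which gives (1) and (2) of Proposition \ref{Tower}. For (3), let $g,h\in G$, and take $M\in\mathcal{M}_k$ agreeing with $M_k$ on $V_kR_k\{g,h\}$. Both $Mg^{-1}$ and $Mh^{-1}$ meet $V_kr$ for some $r\in R_k$, and so $rg,rh\in V_kM_k$.
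\end{proof}

\section{Groups of zero entropy}

Infinite discrete groups have zero entropy, as one sees by taking $U=\{1\}$. We now give two more classes. We use the Gleason--Yamabe theorem in the following form: an almost connected locally compact group has a largest compact normal subgroup, and the quotient by it is a Lie group. Note that an ICC group has no nontrivial compact normal subgroup.

\begin{prop}
\label{Connected}
If $G$ is ICC and its identity component $G^0$ is nontrivial, then $G$ has zero entropy.
\end{prop}

\begin{proof}
The largest compact normal subgroup of $G^0$ is normal in $G$, hence trivial. So $G^0$ is a Lie group, say of dimension $d$. Let $K$ be the largest compact normal subgroup of some open, almost connected subgroup of $G$. Then $K\cap G^0=\{1\}$, so $K$ is profinite and $G^0\times K$ is open in $G$.

There is $u\in G^0$ which generates an infinite discrete subgroup and has $\mathrm{Ad}(u)$ unipotent. Indeed, the nilradical of $G^0$ is simply connected, since its maximal compact subgroup is normal in $G$. If the nilradical is nontrivial, any $u\neq 1$ in it will do. Otherwise $G^0$ is semisimple and noncompact, and we exponentiate a nonzero nilpotent element.

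Let $U=\exp(\mathfrak{b}_r)\times K'$, where $\mathfrak{b}_r$ is the open ball of small radius $r$ in the Lie algebra and $K'$ is an open subgroup of $K$. The set $F=\{1,u,\dots,u^{n-1}\}$ is $U$-separated. We have $\|\mathrm{Ad}(f)\|\leq cn^d$ for $f\in F$, with $c$ independent of $n$, so $U_F\supseteq\exp(\mathfrak{b}_{r/(cn^d)})\times K'$. As conjugation by $u$ preserves $\mu$, it follows that $H(F,U)=O(\log n)$.
\end{proof}

\begin{prop}
\label{TD}
If $G$ is nontrivial, ICC, totally disconnected, compactly generated, unimodular, and amenable, then $G$ has zero entropy.
\end{prop}

\begin{proof}
Let $L$ be a compact open subgroup. As $G$ is compactly generated and noncompact, $L\backslash G$ is the vertex set of an infinite, connected, locally finite graph on which $G$ acts from the right. Write $\beta(r)$ for the size of a ball of radius $r$. Since $G$ is amenable and unimodular, the graph has finite vertex sets $A$ with edge boundary of size at most $\eta|A|$, for every $\eta>0$ \cite{SW}. Passing to a component, we may take $A$ connected. Necessarily $|A|\geq 1/\eta$.

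A finite vertex set $A$ is represented by an $L$-separated subset of $G$, and $L_A$ is its pointwise stabilizer. Put $H(A)=H(A,L)$, which equals $\log(\mu(L)/\mu(L_A))$ by unimodularity. If a vertex $v$ is within distance $r$ of $A$, then its $L_A$-orbit lies in a ball of radius $r$. Thus
\begin{equation}
\label{Step}
H(A\cup\{v\})\leq H(A)+\log\beta(r).
\end{equation}

Suppose there is $\epsilon>0$ with $H(A)>\epsilon|A|$ for all large $A$. We will produce a bounded element outside $L$. Since $\beta(4r+1)\leq\beta(r)^5$ for $r\geq 1$, we can fix $r$ with $\log\beta(4r+1)\leq\epsilon\beta(r)/4$.

Let $n\geq 1$, and take a connected $A$ as above, with $\eta$ small in terms of $\epsilon,r,n$. Let $N\subseteq A$ be maximal with pairwise distances greater than $2r$. The $r$-neighborhood of $A$ has at most $2|A|$ vertices, so $|N|\leq 2|A|/\beta(r)$. As $A$ is connected, $N$ can be listed so that each vertex after the first is within $4r+1$ of an earlier one. By (\ref{Step}), we get $H(N)\leq\epsilon|A|/2$.

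Let $A'$ be the set of vertices whose $n$-ball lies in $A$. If $L_N$ fixed $A'$ pointwise, then (\ref{Step}) would give
$$H(A)\leq H(N)+|A\setminus A'|\log\beta(2r)\leq\big(\epsilon/2+\eta\beta(n)\log\beta(2r)\big)|A|\leq\epsilon|A|.$$
So some element of $L_N$ moves a vertex of $A'$. It moves each vertex of $A$ a distance at most $4r$. After conjugating, we obtain $g_n\notin L$ which moves each vertex of the $n$-ball around $L$ a distance at most $4r$.

The $g_n$ lie in a compact set. A cluster point $g$ lies outside $L$ and moves every vertex a distance at most $4r$. So does each conjugate of $g$. Hence $g$ is bounded, a contradiction.
\end{proof}

\section{Bounded elements and proof of Theorem \ref{Lie}}

The bounded elements of $G$ form a normal subgroup $B(G)$. We need two classical results about it. By a theorem of U\v{s}akov (see \cite[Theorem A]{WY}), a bounded element which lies in a compact subgroup lies in a compact normal subgroup. By a theorem of Tits \cite{T}, if $G$ is a connected Lie group with no nontrivial compact normal subgroup, then $B(G)$ is closed and is the product of the center and a vector subgroup. In particular, it is then isomorphic to some $\mathbb{R}^a\times\mathbb{Z}^b$.

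Call a closed normal subgroup of $G$ \emph{Euclidean} if it is isomorphic to a closed subgroup of a Euclidean space, in such a way that $G$ acts by linear isometries.

\begin{lemma}
\label{Bounded}
If $G$ is not ICC, then it has a nontrivial closed normal subgroup which is compact or Euclidean.
\end{lemma}

\begin{proof}
Assume that $G$ has no nontrivial compact normal subgroup. Then $B(G)$ is torsion-free, and every closed, normal, almost connected subgroup of $G$ is a Lie group with no nontrivial compact normal subgroup.

Suppose $B(G)\cap G^0\neq\{1\}$. The action of $G$ on $B(G^0)\cong\mathbb{R}^a\times\mathbb{Z}^b$ extends linearly to $\mathbb{R}^{a+b}$. The vectors with bounded orbit form a subspace, on which $G$ preserves an inner product. The intersection of this subspace with $B(G^0)$ is the desired subgroup.

Suppose instead that $B(G)\cap G^0=\{1\}$. Let $O$ be an open, almost connected subgroup, and let $g\in B(G)\cap O$. By U\v{s}akov's theorem, $gG^0$ lies in a compact normal subgroup $N/G^0$ of $G/G^0$. As $N$ is a Lie group, $N/G^0$ is finite. So a power of $g$ lies in $B(G)\cap G^0$, whence $g=1$. Thus $B(G)$ is discrete, and its elements have finite conjugacy classes in $G$. A torsion-free group with finite conjugacy classes is abelian. So any nontrivial class in $B(G)$ generates a discrete copy of some $\mathbb{Z}^b$, on which $G$ acts through a finite group.
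\end{proof}

\begin{prop}
\label{Faithful}
A Lie group with a faithful minimal proximal flow is ICC.
\end{prop}

\begin{proof}
Let $X$ be such a flow, and suppose that $G$ is not ICC. Take $N$ from Lemma \ref{Bounded}. We claim that there is a compact, conjugation-invariant set $Q\not\subseteq\{1\}$ with an invariant compatible metric. If $N$ is Euclidean, take a large closed ball in $N$. If $N$ is compact, it has a nontrivial characteristic subgroup $Q$ which is finite, or connected and semisimple. Then $\mathrm{Aut}(Q)$ is compact, and the claim follows.

Fix $x\in X$. In a minimal proximal flow, any finite set can be moved into any nonempty open set. So there is a net $g_i$ with $g_iy\to x$ for all $y\in X$. Passing to a subnet, assume that $g_iqg_i^{-1}\to\varphi(q)$ for all $q\in Q$. The map $\varphi$ is an isometric self-map of a compact metric space, so it is onto. Taking limits in $g_i(qx)=(g_iqg_i^{-1})g_ix$ gives $x=\varphi(q)x$. As $x$ was arbitrary, $Q$ acts trivially, a contradiction.
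\end{proof}

\begin{proof}[Proof of Theorem \ref{Lie}]
By Proposition \ref{Faithful}, the kernel of the action on $\Pi(G)$ contains $\FC(G)$. If the ICC group $G'=G/\FC(G)$ is nontrivial, then either it is infinite and discrete, or Proposition \ref{Connected} applies. In both cases $\Pi(G')$ is a free $G'$-flow, by Theorem \ref{Free}. Since $\Pi(G)$ maps onto $\Pi(G')$, every stabilizer is contained in $\FC(G)$.
\end{proof}

\section{Polynomial growth and proof of Theorem \ref{Growth}}

\begin{fact}
\label{Structure}
Let $G$ be a compactly generated locally compact group.
\begin{enumerate}
\item $G$ has polynomial growth iff there are closed normal subgroups $\{1\}=N_0\leq\dots\leq N_k=G$ with $N_{i+1}/N_i\subseteq B(G/N_i)$ for each $i<k$ \cite{L2}.
\item If $G$ has polynomial growth, then $G/K$ is a Lie group for some compact normal $K$ \cite{L1}.
\item If $N$ is closed and normal and $G/N$ has polynomial growth, then $G/N$ is compactly presented, so $N$ is compactly generated as a normal subgroup \cite[Section 8.A]{CH}.
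\item If $N$ is the closure of the union of a chain of closed normal subgroups $N_i$, then some $N/N_i$ has a compact open $G$-invariant subgroup \cite{RW}.
\end{enumerate}
\end{fact}

\begin{lemma}
\label{Quotient}
If $G$ is compactly generated and not of polynomial growth, then it has a nontrivial, second countable ICC quotient. If $G$ is unimodular, this quotient can be taken unimodular.
\end{lemma}

\begin{proof}
By the Kakutani--Kodaira theorem, we may factor out a compact normal subgroup and assume that $G$ is second countable. Consider the closed normal subgroups $N$ such that $G/N$ is not of polynomial growth and the modular function of $G/N$ pulls back to that of $G$. The second condition passes from $N$ to a larger $N'$ whenever conjugation by $G$ preserves the Haar measure of $N'/N$.

Let $(N_i)$ be a chain of such subgroups, and let $N$ be the closure of its union. By Fact \ref{Structure}(4), there are $i$ and a normal subgroup $K$ of $G$ such that $K/N_i$ is compact and open in $N/N_i$. So $N$ satisfies the modular condition, and $N=\bigcup_jKN_j$. If $G/N$ had polynomial growth, then Fact \ref{Structure}(3) would give $N=KN_j$ for some $N_j\supseteq N_i$. Then $N/N_j$ would be compact, and $G/N_j$ would have polynomial growth. So $N$ belongs to our family.

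By Zorn's lemma, the family has a maximal member $N$. Suppose that $G/N$ is not ICC, and take $N'/N$ from Lemma \ref{Bounded}. Conjugation preserves the Haar measure of $N'/N$, so $G/N'$ has polynomial growth by maximality. As $N'/N\subseteq B(G/N)$, Fact \ref{Structure}(1) shows that $G/N$ has polynomial growth, a contradiction.
\end{proof}

The converse direction takes some work, because a compact normal subgroup can act nontrivially on a minimal proximal flow; see Proposition \ref{Field}.

\begin{prop}
\label{PolySA}
A compactly generated group $G$ of polynomial growth is strongly amenable.
\end{prop}

\begin{proof}
Suppose that $X$ is a nontrivial minimal proximal flow, and take $K$ from Fact \ref{Structure}(2). By Fact \ref{Structure}(1) and Theorem \ref{Lie}, $G/K$ is strongly amenable. So $X/K$ is a point, meaning that $K$ is transitive on $X$.

We first arrange that a minimal normal subgroup acts nontrivially. Let $\sigma$ be a nontrivial finite-dimensional representation of $K$ contained in $C(X)$. Among the closed normal subgroups of $G$ contained in $K$, choose $N$ minimal with $\sigma(N)\neq\{1\}$. Zorn's lemma applies, since closed subgroups of a compact Lie group satisfy the descending chain condition. Let $N'$ be the largest normal subgroup of $G$ inside $N\cap\ker\sigma$. The functions in $\sigma$ descend to $X/N'$. So after replacing $G$ and $X$ by $G/N'$ and $X/N'$, we may assume that $N$ is a minimal nontrivial closed normal subgroup, and that it acts nontrivially.

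Fix $x\in X$. Let $P$ be its stabilizer, and put $D=N\cap P$. Then $G=KP$ and $D\neq N$. Since $X$ is proximal and $K$ is compact, $x\in\overline{Py}$ for every $y\in X$. Applying this to $y\in Nx$, we see that
\begin{equation}
\label{Meets}
\text{every nonempty closed subset of } N \text{ normalized by } P \text{ meets } D.
\end{equation}
Let $P^*$ be the preimage in $P$ of $(G/K)^0$. This is an open normal subgroup of $P$. It is almost connected, so it has finite orbits in every continuous action on a discrete set. The group $P/P^*$ is finitely generated, and it is virtually nilpotent by Gromov's theorem \cite{Gr}.

The compact group $N$ has no proper nontrivial closed characteristic subgroup. It is therefore abelian, or a product of nonabelian simple groups which are finite or compact connected Lie (see \cite[Chapter 9]{HM} and \cite[Section 8.2]{RZ}). We contradict (\ref{Meets}) in each case.

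\medskip
\emph{Case 1: $N$ is abelian.} Let $M$ be a simple subquotient of the discrete $\mathbb{Z}P$-module dual to $N/D$. Its dual $\widehat{M}$ is a subquotient of $N/D$. So by (\ref{Meets}), every nonempty closed invariant subset of $\widehat{M}$ contains the trivial character.

Being simple, $M$ is a vector space over a prime field $k$. It contains a finite-dimensional simple $kP^*$-submodule, whose translates span $M$. So $M=\bigoplus_iM_i$, where the $M_i$ are the $P^*$-isotypic components, and $P$ permutes these transitively. Each $M_i$ is a simple module for the integral group ring of its stabilizer. The group $P^*$ acts on $M_i$ through a finite group, so this stabilizer acts through a virtually polycyclic group. Simple modules over virtually polycyclic groups are finite \cite{R}. Hence the characters which are nontrivial on every $M_i$ form a nonempty closed invariant set, a contradiction.

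\medskip
\emph{Case 2: $N=\prod_{i\in I}S_i$ with $S_i$ nonabelian and simple.} The group $G$ acts transitively on $I$ with open stabilizers. Since $G=PK$, there are finitely many $P$-orbits. Give the $S_i$ compatible metrics $d$ which are preserved by all isomorphisms between them, using the discrete metric or the Killing form. Let $D_i$ be the projection of $D$ to $S_i$. If $D_i\neq S_i$ for some $i$, then for small $\delta>0$, the set
$$\{n\in N: d(n_j,D_j)\geq\delta \text{ for all } j\in Pi\}$$
contradicts (\ref{Meets}). So $D$ maps onto every $S_i$.

Write $i\sim j$ if the maps $D\to S_i$ and $D\to S_j$ have the same kernel. This is a $P$-invariant equivalence relation. If it were equality, then $D$ would map onto each finite subproduct by Goursat's lemma, giving $D=N$. So some class $J$ has at least two elements.

We claim that there are distinct $i,j\in J$ such that $P_ij$ and $P_ji$ are finite, where subscripts denote stabilizers. This is clear if $J$ is finite. Otherwise, take a finite-index subgroup $Q\supseteq P^*$ of $P$ with $Q/P^*$ nilpotent. Some $i\in J$ has infinite orbit under the setwise stabilizer $Q_J$. As $P^*i$ is finite, $Q_iP^*$ is a proper subgroup of $Q_JP^*$. By nilpotency, it is normalized by some $g\in Q_J\setminus Q_iP^*$. For $j=gi$, we have $Q_ij\subseteq gP^*i$ and $Q_ji\subseteq P^*i$, which proves the claim.

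The $P$-translates of $\{i,j\}$ are thus the edges of a locally finite graph on $Pi\cup Pj$, with no isolated vertices. Fix a nonzero value $\delta$ of $d(\cdot,1)$. Let $\Sigma$ be the set of $n\in N$ such that every vertex lies on an edge $\{k,l\}$ with $n_k=1$ and $d(n_l,1)=\delta$. This set is closed and normalized by $P$. It is nonempty: take $d(n_l,1)=\delta$ on a maximal independent set, and $n_k=1$ elsewhere. It misses $D$, because the ends of an edge are equivalent. This contradicts (\ref{Meets}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Growth}]
One direction is Proposition \ref{PolySA}. For the other, suppose that $G$ is strongly amenable but not of polynomial growth. Let $G'$ be the unimodular quotient given by Lemma \ref{Quotient}. It is compactly generated and strongly amenable, hence amenable. By Proposition \ref{Connected} or \ref{TD}, it has zero entropy. By Theorem \ref{Free}, the nontrivial group $G'$ acts freely on the one-point flow $\Pi(G')$, which is absurd.
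\end{proof}

If $G$ is connected, or is a compactly generated Lie group, then the quotient in Lemma \ref{Quotient} is a Lie group. Theorem \ref{Lie} then applies to it without unimodularity.

\begin{cor}
A connected locally compact group, or a compactly generated Lie group, is strongly amenable iff it has polynomial growth.
\end{cor}

\section{Two examples}
\label{Examples}

\begin{prop}
\label{Field}
There is a second countable, unimodular group of polynomial growth which has no nontrivial ICC quotient and is not strongly amenable.
\end{prop}

\begin{proof}
Let $k$ be a countably infinite discrete field of characteristic $2$. Let $X$ be the dual of its additive group, and put $G=X\rtimes k^\times$. As $X$ is compact, open, and normal with abelian quotient, $G$ is unimodular, has polynomial growth, and has no nontrivial ICC quotient.

The affine action of $G$ on $X$ is transitive. Given $\chi,\chi'\in X$ and a finite $F\subseteq k$, the elements $a$ such that $\chi$ and $\chi'$ agree on $aF$ form an additive subgroup of finite index in $k$. This subgroup has a nonzero element, so the action is proximal.
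\end{proof}

\begin{prop}
\label{Tree}
Let $T$ be the $3$-regular tree, and let $G\leq\mathrm{Aut}(T)$ be the stabilizer of an end. Then $G$ is compactly generated, ICC, of exponential growth, and strongly amenable.
\end{prop}

\begin{proof}
The first three properties hold because $G$ acts properly and vertex-transitively on $T$, and $T$ has no nontrivial automorphism of bounded displacement. Measure height towards the fixed end. For a vertex $v$, let $T_v$ be the subtree consisting of $v$ and its descendants, and let $R_v\leq G$ consist of the elements supported on $T_v$. The groups $R_v$ are conjugate, and the quotient of $G$ by the closure of their union is $\mathbb{Z}$.

Suppose that $X$ is a nontrivial minimal proximal flow, and fix a vertex $o$. Since $\mathbb{Z}$ is strongly amenable, some $r\in R_o$ acts nontrivially. Choose $\varphi\in C(X)$ such that $O=\{x:|\varphi(rx)-\varphi(x)|>4\}$ is nonempty, and a finite $E\subseteq G$ with $X=EO$. Let $\rho\geq 1$ be so large that $Eo$ lies in the $\rho$-ball around $o$, and the pointwise stabilizer $L$ of this ball satisfies $|\varphi(lx)-\varphi(x)|\leq 1$ for all $l\in L$ and $x\in X$.

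Choose $g_i\in G$ so that the vertices $g_io$ form a maximal family with pairwise distances greater than $4\rho$. Fix $y\in X$, and consider the closed sets
$$X_i=\{x\in X:|\varphi(h^{-1}x)-\varphi(h^{-1}y)|\geq 1\text{ for some }h\in g_iE\}.$$
We claim that they have a common point. It suffices to treat finitely many, say $X_1,\dots,X_n$, listed so that the heights of the $g_io$ do not increase.

Start with any $x_0$. Given $x_{i-1}$, choose $h_i\in g_iE$ with $h_i^{-1}x_{i-1}\in O$. Let $x_i$ be either $x_{i-1}$ or $h_irh_i^{-1}x_{i-1}$, chosen so that $|\varphi(h_i^{-1}x_i)-\varphi(h_i^{-1}y)|\geq 2$. Now let $j>i$. The $2\rho$-ball around $g_io$ is connected, omits $h_jo$, and contains a vertex higher than $h_jo$. So it misses $T_{h_jo}$, and $h_jrh_j^{-1}$ fixes it pointwise. It follows that $h_i^{-1}x_n\in Lh_i^{-1}x_i$, so $x_n\in X_i$ for every $i\leq n$. This proves the claim.

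Let $x$ be a common point. The set $Q$ of elements moving $o$ a distance at most $4\rho$ is compact, and each $g\in G$ has $gg_i\in Q$ for some $i$. So the orbit of $(x,y)$ lies in
$$QE\cdot\{(z,z'):|\varphi(z)-\varphi(z')|\geq 1\}.$$
This compact set misses the diagonal, contradicting proximality.
\end{proof}

The group $G$ is cocompact in $\mathrm{Aut}(T)$, so it acts proximally on $\Pi(\mathrm{Aut}(T))$. By Proposition \ref{Tree}, it fixes a point there. Hence this flow is a factor of $\mathrm{Aut}(T)/G=\partial T$, which is itself minimal and proximal. As a minimal proximal flow has no endomorphism but the identity, we obtain the following, which also shows that Proposition \ref{TD} needs amenability.

\begin{cor}
The universal minimal proximal flow of $\mathrm{Aut}(T)$ is $\partial T$.
\end{cor}

\begin{thebibliography}{GTWZ}

\bibitem[CH]{CH} Y. Cornulier and P. de la Harpe, \emph{Metric geometry of locally compact groups}, EMS Tracts in Mathematics 25, 2016.

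\bibitem[FTV]{FTV} J. Frisch, O. Tamuz, and P. Vahidi Ferdowsi, Strong amenability and the infinite conjugacy class property, \emph{Invent. Math.} \textbf{218} (2019).

\bibitem[G1]{G1} S. Glasner, \emph{Proximal flows}, Lecture Notes in Mathematics 517, Springer, 1976.

\bibitem[G2]{G2} S. Glasner, Proximal flows of Lie groups, \emph{Israel J. Math.} \textbf{45} (1983).

\bibitem[GTWZ]{GTWZ} E. Glasner, T. Tsankov, B. Weiss, and A. Zucker, Bernoulli disjointness, \emph{Duke Math. J.} \textbf{170} (2021).

\bibitem[Gr]{Gr} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} \textbf{53} (1981).

\bibitem[HM]{HM} K. H. Hofmann and S. A. Morris, \emph{The structure of compact groups}, de Gruyter, 1998.

\bibitem[KS]{KS} B. Kitchens and K. Schmidt, Automorphisms of compact groups, \emph{Ergodic Theory Dynam. Systems} \textbf{9} (1989).

\bibitem[LT]{LT} A. Le Boudec and T. Tsankov, Continuity of the stabilizer map and irreducible extensions, arXiv:2302.03083.

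\bibitem[L1]{L1} V. Losert, On the structure of groups with polynomial growth, \emph{Math. Z.} \textbf{195} (1987).

\bibitem[L2]{L2} V. Losert, On the structure of groups with polynomial growth II, \emph{J. London Math. Soc.} \textbf{63} (2001).

\bibitem[RW]{RW} C. D. Reid and P. R. Wesolek, The essentially chief series of a compactly generated locally compact group, \emph{Math. Ann.} \textbf{370} (2018).

\bibitem[RZ]{RZ} L. Ribes and P. Zalesskii, \emph{Profinite groups}, Springer, 2000.

\bibitem[R]{R} J. E. Roseblade, Group rings of polycyclic groups, \emph{J. Pure Appl. Algebra} \textbf{3} (1973).

\bibitem[SW]{SW} P. M. Soardi and W. Woess, Amenability, unimodularity, and the spectral radius of random walks on infinite graphs, \emph{Math. Z.} \textbf{205} (1990).

\bibitem[T]{T} J. Tits, Automorphismes \`a d\'eplacement born\'e des groupes de Lie, \emph{Topology} \textbf{3}, suppl.\ 1 (1964).

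\bibitem[WY]{WY} T. S. Wu and Y. K. Yu, Compactness properties of topological groups, \emph{Michigan Math. J.} \textbf{19} (1972).

\bibitem[Z]{Z} A. Zucker, A direct solution to the Generic Point Problem, \emph{Proc. Amer. Math. Soc.} \textbf{146} (2018).

\end{thebibliography}

\end{document}
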